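\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ee}{\mathbf e}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\init}{\operatorname{in}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\eps}{\varepsilon}

\title{K-stability of smooth Fano hypersurfaces in quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
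We prove that every smooth Fano complete intersection of a quadric and a hypersurface of degree $d\ge2$ is K-stable, with no restriction on the dimension or the Fano index. We lift an optimal destabilizing valuation to the quadric. Using oscillatory integrals, we then find a point off the hypersurface that forms of degree less than $d$ cannot distinguish from the valuation. Degenerating the quadric at this point gives a contradiction.
\end{abstract}

\section{Introduction}
K-stability selects the Fano varieties that have good moduli spaces, see \cite{Xu25}. For complete intersections there is also the older approach through geometric invariant theory (GIT), where smoothness gives stability for suitable linearizations \cite{Ben14}. A folklore conjecture predicts the same for K-stability: apart from projective spaces and quadrics, every smooth Fano complete intersection should be K-stable.

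For hypersurfaces of dimension $n$ and Fano index $r$, the conjecture was proved by Fujita \cite{Fuj19} when $r=1$, and by Abban and Zhuang \cite{AZ22,AZ23} when $r=2$ or $n\ge r^3$. Recently K.~Liu and H.~Xu \cite{LX26} treated all quartics, as well as degree $d$ in dimension at most $2d$. Their paper also discusses the solutions of the cubic case by Kong--Shen--Zhao--Zhao and by Pan--Wu.

Less is known in higher codimension. Campo, DeVleming and Duarte Guerreiro \cite{CDG26} proved the conjecture for the general member of each family. Among the results on every smooth member, Arezzo, Ghigi and Pirola \cite{AGP06} settled intersections of two quadrics. Zhuang \cite{Zhu20} settled $X_{2,3}\subset\PP^5$, and index one when the dimension is at least ten times the codimension. Hu \cite{Hu26} then used the Abban--Zhuang method to prove that all smooth index-one hypersurfaces in quadrics, $X_{2,n}\subset\PP^{n+2}$, are K-stable.

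A smooth $X_{2,d}\subset\PP^{n+2}$ is Fano exactly when $d\le n$, and its index is $n+1-d$. So \cite{AGP06} and \cite{Hu26} cover the two ends $d=2$ and $d=n$ of this range. We cover all of it.

\begin{maintheorem}\label{main}
Let $2\le d\le n$. Every smooth complete intersection $X_{2,d}\subset\PP^{n+2}$ of a quadric and a hypersurface of degree $d$ is K-stable.
\end{maintheorem}

The quadric is allowed to be singular. For $3\le d\le n-1$ we know of no result in the literature that applies to every smooth member.

Our proof does not estimate local stability thresholds along flags on $X$. We write $X=\{q=f=0\}$, assume $\delta(X)\le1$, and study a divisorial valuation $v$ computing $\delta(X)$, which exists by \cite{LXZ22}. Section~\ref{estimates} provides three tools.

The first, Proposition~\ref{lift}, extends $v$ to the ambient space so that every section lifts with the same value and the equations receive an explicit weight. It holds for all smooth Fano complete intersections.

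The second, Proposition~\ref{move}, produces a point $P$ of the quadric over a discrete valuation ring. Forms of degree less than $d$ are as small at $P$ as they are along $v$, while $f$ is comparatively large there. The argument follows the pattern of the circle method \cite{Bir62}. It rests on a uniform bound for oscillatory integrals, in the spirit of the semicontinuity theorem of Demailly and Koll\'ar \cite{DK01}, which we deduce from theorems of Saito \cite{Sai94} and Musta\c t\u a--Popa \cite{MP20} on minimal exponents. Minimal exponents were applied to the GIT stability of hypersurfaces by Park \cite{Par25}.

The third, Proposition~\ref{degenerate}, degenerates the extended valuation by a torus action on the quadric that fixes $P$. It combines the passage to initial ideals, as used by de Fernex, Ein and Musta\c t\u a \cite{dFEM04}, with the adjunction for basis type divisors of \cite{AZ22}. In Section~\ref{proof} we show that the resulting inequalities are incompatible.

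The last two steps use the automorphisms of the quadric, and we do not prove the conjecture for other multidegrees.

By the Yau--Tian--Donaldson theorem \cite{CDS15,Tia15}, Theorem~\ref{main} has the following consequence.

\begin{maincorollary}
For $2\le d\le n$, every smooth $X_{2,d}\subset\PP^{n+2}$ carries a K\"ahler--Einstein metric.
\end{maincorollary}

\section{Preliminaries}
We work over $\C$ and use the terminology of \cite{KM98} for singularities of pairs.

\subsection{Basic Notions}
A \emph{divisorial valuation} on a function field $L$ is one of the form $\nu=c\cdot\ord_E$ with $c\in\mathbb Q_{>0}$. Together with the trivial valuation, these are the rational-valued Abhyankar valuations. This class is preserved by restriction to subfields, by finite extensions, and by \emph{Gauss extensions} $\nu(\sum g_iz^i)=\min_i\{\nu(g_i)+i\nu(z)\}$ with $\nu(z)\in\mathbb Q$.

For a differential form $\omega$ of top degree $p$ on $L$, put $\nu(\omega)=c(\ord_E\omega+1)$, and put $\nu(\omega)=0$ if $\nu$ is trivial. If $\omega$ generates the canonical sheaf of a normal variety on which $\nu$ has a center, this is the log discrepancy. Taking the residue of $\bigwedge d\log g_i$ along $E$ shows that
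\begin{equation}\label{forms}
\nu(dg_1\wedge\dots\wedge dg_p)\ge\nu(g_1)+\dots+\nu(g_p),
\end{equation}
with equality if and only if the initial forms of the $g_i$ in $\gr_\nu L$ are algebraically independent. In particular $\nu(\omega)$ is unchanged by finite extensions of $L$. For a derivation $\partial$ of $L$, set
\[a(\nu,\partial)=\sup_{g\in L^\times}\{\nu(g)-\nu(\partial g)\}.\]

\begin{lemma}\label{derivation}
Let $L$ be a finite extension of $L'(z)$, with $z$ transcendental over $L'$, and let $\omega'$ be a nonzero top form on $L'$. For every divisorial valuation $\nu$ on $L$,
\[\nu(\omega'\wedge dz)=\nu|_{L'}(\omega')+a(\nu,\partial/\partial z).\]
\end{lemma}
\begin{proof}
We may take $\omega'=dg_1\wedge\dots\wedge dg_{p-1}$, where the $g_i\in L'$ have independent initial forms. Then \eqref{forms} gives $\nu(\partial g/\partial z)+\nu(\omega'\wedge dz)\ge\nu|_{L'}(\omega')+\nu(g)$ for all $g$, with equality for a suitable $g$.
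\end{proof}

Let $G=\bigoplus_{m\ge0}G_m$ be a finitely generated graded domain with $G_0=\C$ and $G_1\ne0$. A valuation on $G$ is \emph{homogeneous} if the value of an element is the minimum of the values of its homogeneous parts. For a homogeneous divisorial $\nu$, set
\[S_m(\nu)=\frac1{m\dim G_m}\max\sum_i\nu(e_i),\qquad S(\nu)=\lim_{m\to\infty}S_m(\nu),\]
where the maximum is over bases $\{e_i\}$ of $G_m$, see \cite{BJ20}. It is attained by the bases compatible with the filtration defined by $\nu$. Recall that two filtrations of a vector space always have a common compatible basis. Replacing $\nu$ by the twist $\nu+s\deg$ adds $s$ to $S(\nu)$. By \eqref{forms}, it adds $s\deg\omega$ to $\nu(\omega)$ when $\omega$ is homogeneous.

Now let $X=\{f_1=\dots=f_c=0\}\subset\PP^{N-1}$ be a smooth Fano complete intersection of dimension $n=N-1-c$, with $d_j=\deg f_j\ge2$. Write
\[R=\C[x_1,\dots,x_N]/(f_1,\dots,f_c),\qquad Z=\Spec R,\qquad r=N-\textstyle\sum d_j.\]
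The residue form $\omega_Z$ has degree $r$, and we put $A(\nu)=\nu(\omega_Z)$. A divisorial valuation $v$ on $X$ gives a homogeneous valuation on $R$ by $v(g)=v(g/x^m)$ for $g\in R_m$, where $x$ is a general linear form. Then $A(v)$ is its log discrepancy on $X$, and the stability threshold is
\[\delta(X)=\inf_v\frac{A(v)}{rS(v)}.\]
By \cite{FO18,BJ20,LXZ22}, $X$ is K-stable if and only if $\delta(X)>1$.

\subsection{Optimal Degenerations}\label{optimal}
\begin{theorem}[{\cite[Theorem 1.2]{LXZ22}, \cite[Theorem 1.1]{BLZ22}}]\label{minimizer}
If $\delta=\delta(X)\le1$, there is $v=\ord_E$ with $A(v)=\delta rS(v)$. It induces a special test configuration whose central fiber $X_0$ satisfies $\delta(X_0)=\delta$.
\end{theorem}

Fix such a $v$, and let $\bar R=\gr_vR$ and $\bar Z=\Spec\bar R$. The closure of a general hyperplane section in the test configuration is a $\mathbb Q$-Cartier Weil divisor. Let $H_0$ be its restriction to $X_0$, so that $-K_{X_0}\sim rH_0$. By \cite[Corollary 5.25]{KM98} and Kawamata--Viehweg vanishing, $\bar R=\bigoplus_mH^0(X_0,mH_0)$. Hence $\bar R$ is a finitely generated normal domain.

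Besides the degree, $\bar R$ is graded by the value of $v$, which we call the \emph{weight}. If $B\subset Z$ is the closure of the center of $v$, the part of weight zero is $\C[B]$, which is generated in degree one.

On the spectrum of the Rees algebra $\bigoplus_\lambda t^{-\lambda}\{v\ge\lambda\}$, the form $t^{-A(v)}\omega_Z\wedge dt$ has neither zeros nor poles. By adjunction along $t=0$ it gives a generator $\bar\omega$ of the canonical sheaf of $\bar Z$, of degree $r$ and weight $A(v)$. For a divisorial valuation $\mu$ on $\bar R$, not necessarily centered on $\bar Z$, put $A(\mu)=\mu(\bar\omega)$.

\begin{lemma}\label{test}
Let $\mu$ be a divisorial valuation on $\bar R$ that is homogeneous for both gradings and nonnegative on $\C[B]$. Then $A(\mu)\ge\delta rS(\mu)$.
\end{lemma}
\begin{proof}
Let $l\ge0$ be the minimum of $\mu$ on $\C[B]_1$. For $M\gg0$ the twist $\mu+M\operatorname{wt}-l\deg$ is nonnegative on $\bar R$ and vanishes on an element of degree one. So it comes from a valuation on $X_0$, and $\delta(X_0)=\delta$ gives
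\[A(\mu)+MA(v)-lr\ge\delta r\big(S(\mu)+MS(v)-l\big).\]
The terms containing $M$ cancel, and $lr(1-\delta)\ge0$.
\end{proof}

\subsection{The Minimal Exponent}
Let $F$ be a nonconstant polynomial with $F(x)=0$, and let $b_{F,x}(s)$ be its local Bernstein--Sato polynomial. The \emph{minimal exponent} $\tilde\alpha_x(F)$ is the negative of the largest root of $b_{F,x}(s)/(s+1)$. It is $\infty$ if $dF(x)\neq0$, and we also set it to be $\infty$ if $F(x)\ne0$. It is lower semicontinuous in $x$, and we write $\tilde\alpha(F)=\min_x\tilde\alpha_x(F)$.

\begin{theorem}\label{exponent}
\begin{enumerate}
\item \textup{(\cite[Theorem E(1)]{MP20})} If $V\ni x$ is a smooth subvariety and $F|_V\ne0$, then $\tilde\alpha_x(F)\ge\tilde\alpha_x(F|_V)$.
\item \textup{(\cite{Sai94})} If $F_1,F_2$ are weighted homogeneous polynomials in disjoint sets of variables, then $\tilde\alpha(F_1+F_2)=\tilde\alpha(F_1)+\tilde\alpha(F_2)$.
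\end{enumerate}
\end{theorem}

In particular, an ordinary double point in $p$ variables has minimal exponent $p/2$.

\section{Estimates for Valuations on the Cone}\label{estimates}

\subsection{Lifting an Optimal Valuation}\label{lifting}
In this subsection $X$ is any smooth Fano complete intersection with $\delta(X)\le1$, and we keep the notation of Subsection~\ref{optimal}. Order the coordinates so that $\Delta=\det(\partial f_j/\partial x_{n+1+i})_{1\le i,j\le c}$ does not vanish identically on $B$. Then $x_1,\dots,x_{n+1},f_1,\dots,f_c$ are \'etale coordinates on $\{\Delta\ne0\}\subset\C^N$. Let $\zeta_1,\dots,\zeta_{n+1},\xi_1,\dots,\xi_c$ be the dual commuting vector fields. The $\zeta_i$ are tangent to $Z$. Define
\begin{equation}\label{tau}
a=\max_ia(v,\zeta_i),\qquad b=\max\{v(h):0\ne h\in R_1\},\qquad\tau=\max\{a,b\}.
\end{equation}
We have $a>0$, since some function vanishing on $B$ has a derivative that does not. For $t>0$, Taylor expansion in $f_1,\dots,f_c$ defines a homogeneous valuation on $\C[x][\Delta^{-1}]$:
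\[w_t(g)=\min_{I\in\mathbb N^c}\big\{v(\xi^Ig|_Z)+t|I|\big\}.\]

\begin{proposition}\label{lift}
Every $g\in R_m$ has a lift $\tilde g\in\C[x]_m$ with $w_\tau(\tilde g)=v(g)$.
\end{proposition}
\begin{proof}
Call $t$ \emph{good} if the statement holds for $w_t$. It suffices to test finitely many $g$ whose initial forms generate $\bar R$, so all large $t$ are good. For each such $g$, the lifts with $w_t(\tilde g)\ge v(g)$ form a finite-dimensional affine space that shrinks as $t$ decreases. Suppose $\tau$ is not good. Then there is a least good number $t_0>\tau$. It is rational, since it satisfies an equation $v(\xi^I\tilde g|_Z)+t_0|I|=v(g)$ with $I\ne0$. We will contradict Lemma~\ref{test}.

\emph{Step 1: the graded ring.} Let $G=\gr_{w_{t_0}}\C[x]$, and let $F_j$ and $\bar\Delta$ be the initial forms of $f_j$ and $\Delta$. Taylor expansion embeds $G$ in $\bar R[\bar\Delta^{-1}][F_1,\dots,F_c]$. Take a homogeneous basis of $R$ compatible with $v$, and lift it with the same values. The products of these lifts with the monomials in the $f_j$ form a basis of $\C[x]$, and their initial forms are linearly independent. Hence $G$ is free over $\C[F]$ and $G/(F)=\bar R$. So $G$ is finitely generated and normal.

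The derivations $\partial_j=\partial/\partial F_j$ are the initial forms of the $\xi_j$. They therefore preserve $G[\bar\Delta^{-1}]$, which gives $G[\bar\Delta^{-1}]=\bar R[\bar\Delta^{-1}][F]$. As in Subsection~\ref{optimal}, the form $dx_1\wedge\dots\wedge dx_N$ induces a generator of the canonical sheaf of $\Spec G$. Its ratio to $\bar\omega\wedge dF_1\wedge\dots\wedge dF_c$ is a unit of $\bar R[\bar\Delta^{-1}][F]$, so it does not involve $F$. By adjunction it is a unit of $\bar R$, hence a constant.

Some $\partial_j$ does not preserve $G$. Otherwise $G$ would contain the constant term in $F$ of each of its elements. Each generator $g$ would then have a lift with $v(\xi^I\tilde g|_Z)+t_0|I|>v(g)$ for all $I\ne0$, and $t_0$ could be lowered. By normality, we may thus assume that $\partial_1$ does not preserve $G_{\mathfrak p}$ for some height one prime $\mathfrak p$.

\emph{Step 2: derivations of degree $-1$.} We claim that $h^{d_j-1}\partial_j$ preserves $G$ for every $h\in\C[B]_1$. Each $\zeta_i$ lowers $w_{t_0}$ by at most $a<t_0$. So the component of weight $-t_0$ of $\partial/\partial x_i$ is
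\[\sum_j\frac{\partial f_j}{\partial x_i}\Big|_B\cdot\partial_j,\]
and this derivation preserves $G$. Given a height one prime $\mathfrak q$, choose $h_0\in\C[B]_1$ of least order along $\mathfrak q$. The ratios $x_i|_B/h_0$ define a $G_{\mathfrak q}$-point of $X$. As $X$ is smooth, the matrix $\big(h_0^{1-d_j}\,\partial f_j/\partial x_i|_B\big)$ has an invertible $c\times c$ minor over $G_{\mathfrak q}$. Hence $h_0^{d_j-1}\partial_j$, and with it $h^{d_j-1}\partial_j$, preserves $G_{\mathfrak q}$. This proves the claim.

It follows that $\C[B]_1\subset\mathfrak p$. Thus $\mathfrak p$ is a minimal prime of a bihomogeneous element, and $\nu_0=\ord_{\mathfrak p}$ is homogeneous for both gradings. Fix $0\ne h\in\C[B]_1$. Since $\nu_0\ge i$ on $h^iG_{m-i}$ and $\sum_{i\ge1}\dim G_{m-i}=\frac mN\dim G_m$, we get
\begin{equation}\label{S0}
NS(\nu_0)\ge1.
\end{equation}

The derivation $D_j=h^{d_j-1}\partial_j$ has degree $-1$ and weight $-t_0$. It kills $G_1$, whose weights are at most $b<t_0$. So a homogeneous generator $g$ of $G$ has $\deg_{F_j}g\le\deg g-1$, and there is $\eta>0$ with $\deg_{F_j}\le(1-\eta)m$ on $G_m$ for all $m$. For a basis $\{e_i\}$ of $G_m$ compatible with $\deg_{F_j}$, this gives
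\begin{equation}\label{rank}
\sum_i\deg_{F_j}e_i=\sum_{p\ge1}\rk(D_j^p|_{G_m})\le\sum_{1\le p\le(1-\eta)m}\dim G_{m-p}=(1-\eta^N+o(1))\frac mN\dim G_m.
\end{equation}

\emph{Step 3: a destabilizing valuation on $\bar Z$.} Let $L_j=\C(\bar Z)(F_{j+1},\dots,F_c)$, and set
\[m_j=a(\nu_0|_{L_{j-1}},\partial_j),\qquad\mu=\nu_0|_{\C(\bar Z)}.\]
Then $m_j\ge\nu_0(F_j)\ge0$, and $m_1\ge1$ by the choice of $\mathfrak p$. Step 1 gives $\nu_0(\bar\omega\wedge dF_1\wedge\dots\wedge dF_c)=1$. By Lemma~\ref{derivation},
\[A(\mu)=1-\textstyle\sum_jm_j\le0.\]

Let $\nu_j$ be the Gauss extension of $\nu_0|_{L_j}$ to $L_0$ in which $F_1,\dots,F_j$ have value zero. The coefficient of $F_j^p$ in $g\in G$ is $\sum_i(-F_j)^i\partial_j^{p+i}g/(p!\,i!)$. Hence $\nu_j(g)\ge\nu_{j-1}(g)-m_j\deg_{F_j}g$. Sum this over a basis compatible with $\nu_{j-1}$ and $\deg_{F_j}$, for $j=1,\dots,c$. With \eqref{S0} and \eqref{rank} we obtain
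\[NS(\nu_c)>1-\textstyle\sum_jm_j=A(\mu).\]

Finally, filter $G$ by the lexicographically lowest monomial in $F$. The graded pieces are $F^I\bar R$, and $\nu_c(g)$ is at most the value of $\mu$ on the lowest coefficient of $g$. In degree $m$ these coefficients have average degree $(\frac{n+1}N+o(1))m$. Therefore $(n+1)S(\mu)\ge NS(\nu_c)>A(\mu)$. Since $A(\mu)\le0$ and $0<\delta r\le n+1$, Lemma~\ref{test} now gives
\[A(\mu)\ge\delta rS(\mu)>\frac{\delta r}{n+1}A(\mu)\ge A(\mu),\]
a contradiction.
\end{proof}

\subsection{Moving Off the Hypersurface}
Write $\ee(z)=\exp(z-\bar z)$ for $z\in\C$. Integrals over complex affine spaces are taken with respect to Lebesgue measure.

\begin{lemma}\label{oscillation}
Let $F$ be a weighted homogeneous polynomial with $\tilde\alpha(F)\ge\alpha>0$. Let $g_1,\dots,g_p$ be polynomials, let $\phi$ be smooth with compact support, and let $\eta>0$. There are $C,\eps>0$ such that
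\[I(\Lambda,c)=\int\ee\Big(\Lambda\big(F+\textstyle\sum c_ig_i\big)\Big)\phi\]
satisfies $|I(\Lambda,c)|\le C|\Lambda|^{-2\alpha+\eta}$ for all $\Lambda\in\C$ and $c\in\C^p$ with $|\Lambda|\ge1$ and $|c|\le\eps$.
\end{lemma}
\begin{proof}
Fix a large integer $j$, put $F_c=F+\sum c_ig_i$, and consider
\[\Phi(x_1,x_1',\dots,x_j,x_j',c)=\sum_{i=1}^j\big(F_c(x_i)-F_c(x_i')\big).\]
By Theorem~\ref{exponent}, its minimal exponent is at least $2j\alpha$ at every point with $c=0$. Choose a cutoff function $\chi(c)\ge0$, equal to $1$ for $|c|\le2\eps$, with support so small that the same bound holds on the support of $\psi=\chi(c)\prod\phi(x_i)\bar\phi(x_i')$. Then
\[E(\Lambda)=\int\ee(\Lambda\Phi)\psi=\int|I(\Lambda,c)|^{2j}\chi(c)\,dc\ge0.\]
We have $\int E(\Lambda)e^{-|\Lambda|^2/\rho}d\Lambda=\pi\rho\int e^{-\rho|\Phi|^2}\psi$. Multiplying by $\rho^{\beta-2}$ and integrating over $\rho>0$ gives, for small $\beta>0$,
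\begin{equation}\label{mellin}
\int E(\Lambda)|\Lambda|^{2\beta-2}d\Lambda=\frac{\pi\Gamma(\beta)}{\Gamma(1-\beta)}\int|\Phi|^{-2\beta}\psi.
\end{equation}

The right side extends holomorphically to $0<\operatorname{Re}\beta<2j\alpha$. To see this, use a partition of unity, so that a functional equation $\mathcal P(s)\Phi^{s+1}=b(s)\Phi^s$ holds with $b$ a local Bernstein--Sato polynomial. Integrating by parts $m$ times gives
\[b(s)b(s+1)\cdots b(s+m-1)\int|\Phi|^{2s}\psi=\int|\Phi|^{2s}\Phi^m\psi_m,\]
where $\psi_m$ is a test function depending polynomially on $s$. The last integral is holomorphic for $\operatorname{Re}s>-m/2$. So for $\operatorname{Re}s>-2j\alpha$ the integral $\int|\Phi|^{2s}\psi$ has at most simple poles, at negative integers. In \eqref{mellin} they are cancelled by $1/\Gamma(1-\beta)$.

By Landau's theorem, the Mellin transform of a nonnegative function is singular at its abscissa of convergence. Hence the left side of \eqref{mellin} converges for $\beta=2j\alpha-1$.

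Let $h=|I(\Lambda,c)|$ with $|\Lambda|\ge2$ and $|c|\le\eps$. The function $I$ is bounded and its gradient is $O(|\Lambda|)$. So $|I|\ge h/2$ on a ball about $(\Lambda,c)$ in $\C^{p+1}$ of radius comparable to $h/|\Lambda|$. The convergence above then bounds $h^{2j+2p+2}|\Lambda|^{2\beta-2p-4}$ by a constant. Since $(\beta-p-2)/(j+p+1)\to2\alpha$ as $j\to\infty$, the lemma follows.
\end{proof}

For the rest of the paper,
\[X=\{q=f=0\}\subset\PP^{n+2}\text{ is smooth},\qquad\deg q=2,\qquad3\le d=\deg f\le n,\qquad r=n+1-d.\]
Let $T=\C[x]/(q)$ and $Y=\Spec T$. This cone has dimension $n+2$, and its residue form $\omega_Y$ has degree $n+1$. The singular locus of the projective quadric misses $\{f=0\}$, so $\rk q\ge n+2$.

\begin{lemma}\label{phases}
Let $\alpha=2+r/d$ and let $z$ be a new variable. Then $\tilde\alpha(q)\ge\alpha$ and $\tilde\alpha(f+zq)\ge\alpha$.
\end{lemma}
\begin{proof}
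As $d\ge3$, we have $\alpha=1+(n+1)/d\le(n+2)/2$, which gives the first claim. Let $F=f+zq$. By Euler's formula and the smoothness of $X$, its critical locus is $\{x=0\}$. At a critical point with $z\ne0$ the Hessian has rank at least $n+2$. So $\tilde\alpha_x(F)\ge\alpha$ away from the origin, by Theorem~\ref{exponent}(1).

Give $x_i$ weight $1/d$ and $z$ weight $(d-2)/d$. The weights add up to $\alpha$, and the associated Euler field $\mathcal E$ satisfies $\mathcal EF=F$. With $\mathcal D$ the Weyl algebra, $b_F(s)/(s+1)$ is the minimal polynomial of $s$ on $\mathcal M=(s+1)\big(\mathcal D[s]F^s/\mathcal D[s]F^{s+1}\big)$. Suppose it has a root $-\beta$ with $\beta<\alpha$. Then $\mathcal M/(s+\beta)\mathcal M$ is nonzero and supported at the origin, and $\mathcal E$ acts by $-\beta$ on its generator $(s+1)F^s$. By Kashiwara's equivalence, such a module is a sum of copies of the delta module. There all eigenvalues of $\mathcal E$ are at most $-\alpha$, a contradiction.
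\end{proof}

Below, $O$ denotes the local ring of a closed point on a smooth curve, $K$ is its fraction field, and $\val$ is a positive rational multiple of its order function.

\begin{proposition}\label{move}
Let $u$ be a divisorial valuation centered on $Z$. Let $g_1,\dots,g_p$ be forms of degrees between $1$ and $d-1$ that are nonzero on $Z$. For every rational $\lambda_0>dA(u)/r$ there are $(O,\val)$ and $P\in Y(O)$ with
\[\val g_i(P)=u(g_i)\quad\text{for all }i,\qquad\val f(P)\le\lambda_0.\]
\end{proposition}
\begin{proof}
We may assume that the $g_i$ include all coordinates and a nonzero partial derivative of $q$. Choose an integer $s$ so large that $b_i=u(g_i)+s\deg g_i$ and $\lambda=\lambda_0+sd$ satisfy $0<b_i<\lambda$. For a test function $\chi\ge0$ on $(\C^*)^p$ and a small real $e>0$, set
\[\chi_e(x)=\chi\big(e^{-b_1}g_1(x),\dots,e^{-b_p}g_p(x)\big),\qquad J_e(\Lambda)=\int_Y\ee(\Lambda f)\chi_e\,|\omega_Y|^2.\]
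The support of $\chi_e$ lies in the unit ball, and $dq\ne0$ on it. On its intersection with $Y$ we also have $dq\wedge df\ne0$, by Euler's formula and the smoothness of $X$. So Fourier inversion gives, up to positive constants,
\begin{equation}\label{inversion}
J_e(\Lambda)=\int\!\!\int\ee(\Lambda'q+\Lambda f)\chi_e\,dx\,d\Lambda',\qquad\int_Z\chi_e\,|\omega_Z|^2=\int J_e(\Lambda)\,d\Lambda.
\end{equation}

Write $u=c\cdot\ord_E$ and let $t$ be a local equation of $E$ at a general point. On the region $e^c\le|t|\le2e^c$ near this point, $|g_i|$ is comparable to $e^{u(g_i)}$, and the volume for $|\omega_Z|^2$ is comparable to $e^{2A(u)}$. Dilating the region by $e^s$, we see that $\chi$ can be chosen so that
\begin{equation}\label{lower}
\int_Z\chi_e\,|\omega_Z|^2\ge C^{-1}e^{2(A(u)+sr)}.
\end{equation}
Here and below, $C$ denotes constants independent of $e$ and $\Lambda$.

Next we show that, for small $\eta>0$,
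\begin{equation}\label{high}
|J_e(\Lambda)|\le C|\Lambda|^{-2-2r/d+\eta}\qquad\text{whenever }|\Lambda|\ge e^{-\lambda}.
\end{equation}
Expand $\chi_e=\int\hat\chi(\theta)\,\ee(\sum\theta_ie^{-b_i}g_i)\,d\theta$, with $\hat\chi$ rapidly decreasing. For $|\Lambda|\ge e^{-\lambda}$ we have $e^{-b_i}\le|\Lambda|^{1-\gamma}$, where $\gamma=1-\max b_i/\lambda>0$. Thus the terms with $|\theta|\le|\Lambda|^{\gamma/2}$ perturb a phase $\Lambda F$ by $\Lambda\sum c_ig_i$ with $|c|\le|\Lambda|^{-\gamma/2}$. The other terms contribute less than any power of $|\Lambda|$. So the bound of Lemma~\ref{oscillation} remains valid in this range when the amplitude is multiplied by $\chi_e$.

Split the first integral in \eqref{inversion} by a cutoff function of $z=\Lambda'/\Lambda$ that equals $1$ on a large disc. On the outer part use the phase $\Lambda'(q+z^{-1}f)$, treating $z^{-1}f$ as a further small perturbation. By Lemma~\ref{phases}, the integral in $x$ is $O(|\Lambda'|^{-2\alpha+\eta})$. Integrating over $|\Lambda'|\ge|\Lambda|$ gives $O(|\Lambda|^{2-2\alpha+\eta})$. On the inner part write $d\Lambda'=|\Lambda|^2dz$ and use the phase $\Lambda(f+zq)$ in the variables $(x,z)$. This gives the same bound, which is \eqref{high}.

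Suppose that the supremum of $|e^{-\lambda}f|$ on $Y\cap\operatorname{Supp}\chi_e$ tends to zero with $e$. Then for small $e$ and every $\Lambda$ we have $|J_e(\Lambda)|\le J_e(0)\le2|J_e(e^{-\lambda})|$. Use this for $|\Lambda|\le e^{-\lambda}$, and \eqref{high} elsewhere. By \eqref{inversion},
\[\int_Z\chi_e\,|\omega_Z|^2\le Ce^{\lambda(2r/d-\eta)}.\]
For small $\eta$ this contradicts \eqref{lower}, because $\lambda r/d>A(u)+sr$.

So the supremum does not tend to zero. Choose a positive integer $D$ making all $Db_i$ and $D\lambda$ integral, and consider the immersion
\[Y\times\mathbb G_m\to\mathbb A^p\times\PP^1\times\mathbb A^1,\qquad(x,\rho)\mapsto\big((\rho^{-Db_i}g_i(x))_i,\ \rho^{-D\lambda}f(x),\ \rho\big).\]
The closure of its image meets $(\C^*)^p\times(\PP^1\setminus\{0\})\times\{0\}$. Take a curve in the closure that passes through such a point and meets the image, and normalize it. This gives $O$, a point $x\in Y(K)$ and a nonzero $\rho$ in the maximal ideal. With $\val(\rho)=1/D$ we have $\val g_i(x)=b_i$ and $\val f(x)\le\lambda$. Then $P=\rho^{-Ds}x$ has the required properties. It is integral because the coordinates are among the $g_i$.
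\end{proof}

\subsection{Degenerating the Quadric at a Point}
We begin with a bound for basis type divisors on $Y$, obtained by the adjunction argument of \cite{AZ22}.

\begin{lemma}\label{quadric}
Let $z_1,\dots,z_p$ be independent linear forms such that $q$ has rank $\varrho\ge3$ on their common kernel. Let $0<\theta<\frac{\varrho-2}{\varrho-1}$. For $j\gg0$ and every basis $\{e_i\}$ of $T_j$, the pair
\[\Big(Y,\ \frac1{\varrho-1}\sum_{i=1}^p\operatorname{div}(z_i)+\theta\,\Gamma\Big),\qquad\Gamma=\frac{n+2}{j\dim T_j}\sum_i\operatorname{div}(e_i),\]
is log canonical.
\end{lemma}
\begin{proof}
Extend the list to $z_1,\dots,z_{n+3-\varrho}$ so that these forms cut out in $Y$ the cone $Y'=\Spec T'$ over a smooth quadric $Q'\subset\PP^{\varrho-1}$. The intermediate sections are normal quadric cones. Filtering $T$ lexicographically by monomials in the $z_i$ gives the graded ring $T'[z]$. To check the log canonical inequality at a given valuation, we may replace $\{e_i\}$ by a basis compatible with both the valuation and this filtration. So it is enough to treat bases compatible with the filtration.

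For such a basis, remove from $\Gamma$ its component along $z_1=0$, restrict the rest to $z_1=0$, and continue with $z_2,z_3,\dots$. The coefficients removed tend to $1$ as $j\to\infty$, since the average exponent of $z_i$ in $T'[z]_j$ is asymptotic to $j/(n+2)$. What remains on $Y'$ is the cone $\Gamma'$ over a positive combination of basis type $\mathbb Q$-divisors of $\mathcal O_{Q'}(1)$. The sum of the coefficients tends to $\varrho-1$, and the part coming from any fixed degree tends to zero.

Now $Q'$ is K-semistable and $-K_{Q'}\sim\mathcal O_{Q'}(\varrho-2)$. Since $\delta_m(Q')\to\delta(Q')\ge1$ by \cite{BJ20} and $\theta(\varrho-1)<\varrho-2$, the pair $(Y',\theta\Gamma')$ is a cone over a log canonical Fano pair for $j\gg0$. So it is log canonical. As $\theta+\frac1{\varrho-1}<1$, repeated inversion of adjunction \cite{Kaw07} proves the claim near the origin, and hence everywhere by homogeneity.
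\end{proof}

Fix $(O,\val)$ with uniformizer $\pi$, and put $T_O=T\otimes O$, $T_K=T\otimes K$ and $Y_O=\Spec T_O$. For a divisorial valuation $\nu$ on $T_K$ extending $\val$, set $A(\nu)=\nu(\omega_Y\wedge d\pi/\pi)$. If $\nu\ge0$ on $T_O$, this is its log discrepancy for the pair $(Y_O,\operatorname{div}\pi)$. A valuation $w$ on $T$ extends to $T_K$ by the Gauss rule with $w(\pi)=\val(\pi)$, and then $A(w)=w(\omega_Y)$.

Suppose we are given linear coordinates over $O$ with the following integer weights: one coordinate $y$ has weight zero, the others have positive weight, and $q$ is homogeneous of positive weight. Let $P\in Y(O)$ be the point where $y=1$ and the other coordinates vanish. For $g\in T_K$, let $\init(g)$ be its term of lowest weight.

\begin{proposition}\label{degenerate}
Let $w\ge0$ be a homogeneous divisorial valuation on $T$. Suppose that for some $l\ge1$ and $\gamma\ge0$,
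\[\val g(P)\ge w(g)-\gamma\qquad\text{for all }g\in T_l.\]
Let $z_1,\dots,z_p$ be linear forms over $O$ whose reductions modulo $\pi$ are as in Lemma~\ref{quadric}, and let $\eps>0$. After a ramified extension of $O$, there is a divisorial valuation $\nu$ on $T_K$, extending $\val$ and nonnegative on $T_O$, such that
\begin{enumerate}
\item $\nu(\init g)\ge w(g)$ for every form $g\in T_K$ of degree at most $d$;
\item $A(\nu)+l\nu(y)\le A(w)+\gamma+\eps$;
\item $(\varrho-1)A(\nu)\ge(\varrho-2)(n+2)S(w)+\sum_i\nu(z_i)-\eps$.
\end{enumerate}
\end{proposition}
\begin{proof}
After an extension, $\varpi=\val(\pi)$ is less than $\eps/2$ and all values of $w$ lie in $\varpi\mathbb Z$. Using a compatible basis, we see that the hypothesis also holds for $g\in T_{K,l}$. Fix a large multiple $j$ of $d!$. Then fix a large $C\in\varpi\mathbb Z$, and finally $0<\eps'<1$ with $\eps'C/j<\eps/2$. Put
\[c=\frac{n+1+l-\eps'}j,\qquad M=\{g\in T_{K,j}:w(g)\ge C\}\subset T_{O,j}.\]
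Let $\init(M)$ be the $O$-module spanned by the initial terms of elements of $M$. Let $\mathfrak a$ and $\mathfrak b$ be the ideals of $T_O$ generated by $M$ and $\init(M)$. Define an integer $e\ge0$ by
\[(e+1)\varpi\le cC-A(w)-\gamma<(e+2)\varpi.\]

We claim that $\pi^ey^l$ is not in the multiplier ideal $\mathcal J(\mathfrak b^c)$. The weights define a $\mathbb G_m$-action on $Y_O$ fixing $P$. It gives an ideal $\tilde{\mathfrak a}\subset T_O[s]$ that restricts to $\mathfrak b$ on $s=0$ and is the pullback of $\mathfrak a$ by the action over $s\ne0$. The restriction theorem \cite[Theorem 9.5.13]{Laz04} says that $\mathcal J(\mathfrak b^c)\subset\mathcal J(\tilde{\mathfrak a}^c)|_{s=0}$. If the claim fails, there is thus $h(x,s)\in\mathcal J(\tilde{\mathfrak a}^c)$, homogeneous of degree $l$ in $x$, with $h(x,0)=\pi^ey^l$. The coefficient $g$ of $s^0$ in $h(s^{-1}\cdot x,s)$ lies in $\mathcal J(\mathfrak a^c)$ and has $g(P)=\pi^e$. Therefore
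\[e\varpi\ge w(g)-\gamma>cC-A(w)-\varpi-\gamma,\]
contrary to the choice of $e$.

Take a log resolution that is equivariant for the scaling action on the cone. By the claim, it carries a homogeneous divisorial valuation $\nu_1$ with
\begin{equation}\label{place}
A_{Y_O}(\nu_1)+e\nu_1(\pi)+l\nu_1(y)\le c\,\nu_1(\mathfrak b).
\end{equation}
We have $\nu_1(\pi)>0$. Indeed, over $K$ the ideal $\mathfrak b$ is the $j$-th power of the ideal $\mathfrak m$ of the origin. So $\nu_1(\pi)=0$ would give $A_{Y_O}(\nu_1)\le(n+1-\eps')\nu_1(\mathfrak m)$. This is impossible, since $Y$ is klt and $(Y,\mathfrak m^{n+1})$ is log canonical.

Rescale so that $\nu_1(\pi)=\varpi$, and let $\nu=\nu_1+s_0\deg$ with $s_0=(C-\nu_1(\mathfrak b))/j\le C/j$. By \eqref{place},
\[A(\nu)+l\nu(y)\le cC+\eps's_0-(e+1)\varpi<A(w)+\gamma+\eps,\]
which is (2). By construction $\nu\ge C$ on $\init(M)$. Multiplying by powers of $\pi$ gives $\nu(\init g)\ge w(g)$ in degree $j$, and taking powers gives (1). Applied to the coordinates, (1) shows that $\nu\ge0$ on $T_O$.

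The modules $M$ and $\init(M)$ have the same colength in $T_{O,j}$, namely $(C-jS_j(w))\dim T_j/\varpi$. Choose an $O$-basis $\{e_i\}$ of $T_{O,j}$ with $\init(M)=\bigoplus\pi^{c_i}Oe_i$. Then $\nu(e_i)\ge C-c_i\varpi$, so $\sum\nu(e_i)\ge jS_j(w)\dim T_j$. Apply Lemma~\ref{quadric} to the reductions of the $e_i$ and $z_i$, and then inversion of adjunction along $\pi=0$. We get
\[A(\nu)\ge\theta(n+2)S_j(w)+\frac1{\varrho-1}\sum_i\nu(z_i).\]
This gives (3), provided $\theta$ was taken close to $\frac{\varrho-2}{\varrho-1}$ and $j$ large.
\end{proof}

\section{Proof of Theorem A}\label{proof}
Let $X=\{q=f=0\}$ be as above, with $3\le d\le n$, and suppose that $\delta(X)\le1$. Let $v$ be given by Theorem~\ref{minimizer}, and let $a,b,\tau$ be as in \eqref{tau}. We abbreviate
\[A=A(v),\qquad S=S(v),\qquad k=d-1,\qquad\sigma=\frac\tau d,\qquad\beta=\frac A{n-1}.\]
Since $0<A\le rS$ and $r\le n-2$, we have
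\begin{equation}\label{beta}
0<\beta<S.
\end{equation}
Our aim is to prove the opposite inequality $S\le\beta$.

Let $\xi$ be the vector field dual to $f$ in Subsection~\ref{lifting}. It is tangent to $Y$, so $w(g)=\min_i\{v(\xi^ig|_Z)+i\tau\}$ is a homogeneous valuation on $T$, with $w(f)=\tau$. Note that $T_l=R_l$ for $l\le k$.

\begin{lemma}\label{w}
The valuation $w$ is divisorial and agrees with $v$ on $T_l$ for $l\le k$. Moreover,
\[A(w)=A+\tau,\qquad(n+2)S(w)\ge(n+1)S+\sigma.\]
\end{lemma}
\begin{proof}
On $\C(x_1,\dots,x_{n+1})(f)$, the valuation $w$ is a Gauss extension of the restriction of $v$. So $w$ is divisorial. As $w(\Delta)=0$, Lemma~\ref{derivation} gives $A(w)=A+\tau$. By Proposition~\ref{lift}, each $g\in R_m$ lifts to $T_m$ with $w$-value $v(g)$. This proves the claim on $T_l$. It also gives a basis of $T_m$ consisting of elements $f^i\tilde g$ of value $i\tau+v(g)$, where $g$ runs through a compatible basis of $R_{m-id}$. The average of $id/m$ over this basis tends to $1/(n+2)$, and the inequality follows.
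\end{proof}

Let $\mathfrak g$ be the span of the linear vector fields $\frac{\partial q}{\partial x_i}\frac\partial{\partial x_j}-\frac{\partial q}{\partial x_j}\frac\partial{\partial x_i}$. They act on each $T_l$, and they generate the tangent sheaf of the smooth locus of $Y$. Define
\[t=\max\Big(\{0\}\cup\{v(g)-v(\vartheta g):\vartheta\in\mathfrak g,\ 0\ne g\in T_l,\ 1\le l\le k\}\Big).\]
The next lemma says that if $t$ is much smaller than $\tau$, we can lower the log discrepancy of $v$ without changing $v$ in low degree.

\begin{lemma}\label{thicken}
There are $\kappa\ge0$ and a divisorial valuation $u$ centered on $Z$ such that $u=v$ on $R_l$ for $l\le k$, and
\[A(u)\le A-\kappa,\qquad t+\kappa\ge\tau-\beta.\]
\end{lemma}
\begin{proof}
First we show that $t\ge b-\beta$. Let $h$ be a linear form with $v(h)=b$. The space $\mathfrak gh$ contains the derivatives of $q$ in all directions of $\ker h$, so its dimension is at least $\rk q-1\ge n+1$. Let $\beta_0$ be the minimum of $v$ on $\mathfrak gh$, so that $t\ge b-\beta_0$. If $\beta_0>0$, these forms vanish on the center of $v$ in $X$. As $X$ has codimension two, $n-1$ of them are part of a system of local coordinates on $X$ at a general point of that center. Hence $A\ge(n-1)\beta_0$, that is, $\beta_0\le\beta$.

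If $t+\beta\ge\tau$, take $u=v$ and $\kappa=0$. Otherwise $\tau=a$ and $t'=t+\beta$ lies in $(0,a)$. Choose $\zeta=\zeta_i$ with $a(v,\zeta)=a$, and define a valuation on $R[\Delta^{-1}]$ by
\[u(g)=\min_{m\ge0}\{v(\zeta^mg)+mt'\}.\]
On $\C(x_1,\dots,x_{n+1})$, this is the pullback under $x_i\mapsto x_i+s$ of the Gauss extension of $v$ in which $s$ has value $t'$. So $u$ is divisorial. It agrees with $v$ on the field generated by the other $n$ coordinates, and it satisfies $u(\Delta)=0$ and $a(u,\zeta)\le t'$. By Lemma~\ref{derivation}, $A(u)\le A-\kappa$ with $\kappa=a-t'$.

Near the generic point of $B$ in $Y$, the operator $\zeta^m$ is a combination, with regular coefficients, of products of at most $m$ elements of $\mathfrak g$. For $g\in T_l$ with $l\le k$, this gives $v(\zeta^mg)\ge v(g)-mt$. Hence $u(g)=v(g)$.
\end{proof}

\begin{lemma}\label{point}
For every $\eps>0$ there are $(O,\val)$, a point $P\in Y(O)$ and weighted coordinates at $P$, as in Proposition~\ref{degenerate}, with the following properties.
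\begin{enumerate}
\item $\val g(P)\ge w(g)$ for all $g\in T_l$ with $l\le k$, and $\val f(P)\le d(S-\kappa/r+\eps)$.
\item The coordinates are $y,z_1,\dots,z_{n+1},y'$, of weights $0,1,\dots,1,2$, and $q=yy'+q'(z)$.
\item There are $1\le l\le k$ and $g_1\in T_{K,l}$ with $\init(g_1)=y^{l-1}z_1$ and $w(g_1)\ge t$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $t>0$, choose $g\in T_l$ and $\vartheta\in\mathfrak g$ with $v(g)-v(\vartheta g)=t$. Apply Proposition~\ref{move} to the valuation $u$ of Lemma~\ref{thicken} and to the following forms: bases of $T_1,\dots,T_k$ compatible with $v$, a partial derivative of $q$ of value zero, and $\vartheta g$ if $t>0$. Since $A(u)\le rS-\kappa$, we obtain (1). Also $dq(P)\not\equiv0$ modulo $\pi$. So the isotropic vector $P$ lies in a hyperbolic plane that splits off over $O$, which gives (2).

If $t=0$, take $g_1=z_1$. Otherwise put $g'=g-g(P)y^l$, so that $w(g')\ge v(g)$ by (1). It has no term of weight zero, and its term of weight one is $y^{l-1}\ell(z)$ for a linear form $\ell$ over $O$. The value $\vartheta_P$ of $\vartheta$ at $P$ is an integral vector with $y'(\vartheta_P)=0$. Therefore
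\[(\vartheta g)(P)=l\,g(P)\,y(\vartheta_P)+\ell(\vartheta_P).\]
The left side has valuation $v(g)-t<\val g(P)$. So after a change of the $z$-coordinates over $O$, we have $\ell=\rho z_1$ with $\val\rho\le v(g)-t$. Take $g_1=g'/\rho$.
\end{proof}

One more lemma is needed for cubic sections of a singular quadric.

\begin{lemma}\label{vertex}
Suppose $d=3$ and $\rk q=n+2$, and let $P_0$ span the radical of $q$. There is $h\in T_1$ with $h(P_0)=1$ and $w(h)\ge2S-\sigma$.
\end{lemma}
\begin{proof}
Let $\gamma=\max\{w(h):h\in T_1,\ h(P_0)\ne0\}$. Choose coordinates over $\C$ with $y(P_0)=1$ and the others vanishing at $P_0$, and give the others weight one. Apply Proposition~\ref{degenerate} at $P_0$, with $l=1$ and the single linear form $y$, so that $\varrho=n+2$. Since $f(P_0)\ne0$, we have $\init(f)=f(P_0)y^3$, and (1) gives $\nu(y)\ge\sigma$. Then (3) and Lemma~\ref{w} give $A(\nu)\ge nS+\sigma-\eps$. By (2),
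\[nS+2\sigma-\eps\le A+\tau+\gamma+\eps\le(n-2)S+3\sigma+\gamma+\eps.\]
Letting $\eps\to0$ gives $\gamma\ge2S-\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For $d=2$, the variety $X$ is K\"ahler--Einstein by \cite{AGP06} and has finite automorphism group, so it is K-stable. See \cite{CDG26} for an algebraic proof.

Let $d\ge3$, suppose $\delta(X)\le1$, and keep the notation of this section. Fix $\eps>0$ and take the data of Lemma~\ref{point}. Let $\varrho$ be the rank of $q$ on $\{z_1=0\}$ modulo $\pi$. Then $\varrho\ge\rk q-2\ge n\ge3$, so $\varrho-2-r\ge d-3\ge0$. There are two cases.

\emph{Case 1: $\varrho-2-r\ge1$.} We will use the single linear form $z_1$.

\emph{Case 2: $\varrho-2-r=0$.} Then $d=3$, $\rk q=n+2$ and $\varrho=n$. In particular $z_1(P_0)\equiv0$ modulo $\pi$, as otherwise $\varrho=n+2$. Take $h$ from Lemma~\ref{vertex} and put $z'=\init(h-h(P)y)$. Both $y$ and $y'$ are partial derivatives of $q$, so they vanish at $P_0$. Hence $z'$ is the part of $h$ of weight one, and $z'(P_0)=1$. So $z_1$ and $z'$ are independent modulo $\pi$, and $q$ still has rank $\varrho$ on their common kernel. We will use these two forms. By Lemma~\ref{point}(1), $w(h-h(P)y)\ge2S-\sigma$.

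Apply Proposition~\ref{degenerate} at $P$ to these forms, with $l=k$ and $\gamma=0$, and let $\nu$ be the resulting valuation. Set $m=0$ in Case 1, and $m=\nu(z')\ge2S-\sigma$ in Case 2. Part (1) of the proposition, applied to $\init(f)=f(P)y^d$ and to $g_1$, gives
\begin{align}
\nu(y)&\ge\sigma-S+\kappa/r-\eps,\label{y}\\
\nu(z_1)+(k-1)\nu(y)&\ge t\ge\tau-\beta-\kappa.\label{z}
\end{align}
Parts (2) and (3), together with Lemma~\ref{w}, give
\begin{align}
A(\nu)&\le rS+\tau-k\nu(y)+\eps,\label{up}\\
A(\nu)&\ge(\varrho-2)\big((n+1)S+\sigma-A(\nu)\big)+\nu(z_1)+m-\eps.\label{down}
\end{align}
From \eqref{up} and \eqref{y} we get
\[(n+1)S+\sigma-A(\nu)\ge dS-k\sigma+k\nu(y)-\eps\ge S+k\kappa/r-d\eps.\]
Insert this into \eqref{down}, and use $\varrho-2\ge r$ and \eqref{z}. With $O(\eps)$ denoting terms bounded by a constant depending only on $n$ times $\eps$, we find
\[A(\nu)\ge(\varrho-2)S+\tau-\beta-(k-1)\nu(y)+m-O(\eps).\]
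Comparing with \eqref{up} yields
\[(\varrho-2-r)S+\nu(y)+m\le\beta+O(\eps).\]
In Case 1 the left side is at least $S$, because $\nu(y)\ge0$. In Case 2 it is at least $(\sigma-S-\eps)+(2S-\sigma)=S-\eps$, by \eqref{y}. Letting $\eps\to0$ gives $S\le\beta$, which contradicts \eqref{beta}. Hence $\delta(X)>1$, and $X$ is K-stable.
\end{proof}

\end{document}
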